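\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ub}{\bar u}
\newcommand{\wb}{\bar w}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[Cahn--Hilliard equation past extinction times]{Error estimates for the sharp interface limit of the Cahn--Hilliard equation past the extinction of droplets}
\author{Claude}
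\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cahn--Hilliard equation converges to the Mullins--Sekerka flow at an algebraic rate on time intervals in which components of the interface disappear. The singularities are required to be of Type~I, and no symmetry or diluteness is assumed. The proof iterates a relative energy estimate whose constant depends neither on the length scale nor on the area of the interface. The estimate is stable under perturbations of the equation, including small noise. We also show that, in three dimensions, small nearly spherical droplets next to an arbitrary smooth interface shrink to round points and produce singularities of this type.
\end{abstract}

\maketitle

\section{Introduction}
We consider the limit $\eps\to0$ in the Cahn--Hilliard equation
\begin{equation}\label{CH}
\begin{aligned}
\partial_tu&=\Delta(w+p),\qquad w=-\eps\Delta u+\eps^{-1}F'(u)&&\text{in }(0,T)\times\D,\\
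\partial_nu&=\partial_n(w+p)=0&&\text{on }(0,T)\times\partial\D,
\end{aligned}
\end{equation}
where $\D\subset\mathbb R^d$, $d=2,3$, is a smooth bounded domain and $F(u)=\frac14(u^2-1)^2$. The function $p\in L^2(0,T;H^1(\D))$ is a perturbation, and $p=0$ gives the usual equation. Formally \cite{Pego}, $u$ tends to a function $\ub=\pm1$ whose jump set $\Gamma(t)$ moves by the Mullins--Sekerka flow
\begin{equation}\label{MS}
\Delta\wb=0\ \text{ in }\D\setminus\Gamma,\qquad\partial_n\wb=0\ \text{ on }\partial\D,\qquad
\wb=\sigma H,\quad 2V=[\partial_\nu\wb]\ \text{ on }\Gamma .
\end{equation}
Here $\sigma=\sqrt2/3$, $\nu$ is the outer normal of $\{\ub=1\}$, $H=\dv_\Gamma\nu$, $V$ is the normal velocity, and $[\cdot]$ is the outer trace minus the inner trace.

The limit is well understood while $\Gamma(t)$ is smooth. It was justified in \cite{ABC} by matched asymptotics and a spectral estimate; see \cite{Le} for a variational approach. Weak--strong uniqueness for \eqref{MS} was proved in \cite{FHLS}. Recently, Dong \cite{Dong} obtained the optimal rate $\eps$ by a relative entropy method.

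Smooth solutions of \eqref{MS} do not last, however. The flow models Ostwald ripening, in which small droplets vanish in finite time. Beyond such a time, convergence is known under radial symmetry \cite{Stoth}, and along subsequences to varifold solutions \cite{Chen}. For mean curvature flow, stability past the extinction of a circle was shown in \cite{FHMM}. We are not aware of an error estimate between \eqref{CH} and \eqref{MS} that crosses a topological change without symmetry. The difficulty is that the constants in the smooth theory blow up with the curvature of the vanishing droplet.

Theorem~\ref{main} provides such an estimate. If the flow has finitely many Type~I extinction times in $(0,T)$ (Definition~\ref{def}), then there are $C,\gamma>0$ such that
\[
\sup_{[0,T]}\N\le C\Big(\eps+\N(0)+\int_0^T\|\nabla p\|^2dt\Big)^\gamma,\qquad
\N=\|u-\ub\|_{L^1}+\big|E_\eps(u)-2\sigma|\Gamma|\big|,
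\]
where $E_\eps$ is the Ginzburg--Landau energy. The argument has three parts.
\begin{itemize}
\item We measure the error by the relative energy of \cite{FLS}. As in \cite{FHLS}, the comparison potential must have its kink on the actual interface; displacements of the interface also enter \cite{Dong}. We move the kink by a mollified height function, with a mollification length tied to the size of the error.
\item A continuation argument shows that, when $\Gamma$ is regular at scale $\rho$, the rescaled error grows by at most a fixed factor in a time of order $\rho^3$. The factor does not depend on the rescaled area, which tends to infinity as $\rho\to0$.
\item Reaching the scale $\rho$ takes $O(|\log\rho|)$ such steps, so the loss is polynomial in $1/\rho$. Below a suitable scale the droplet is treated as an error. The principle that logarithmic accumulation of the growth rate gives polynomial bounds past topological changes goes back to \cite{BMO}.
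\end{itemize}

As a consequence we obtain convergence of the stochastic Cahn--Hilliard equation with small noise past extinction times. In Theorem~\ref{round} we verify the Type~I condition for an open set of three-dimensional initial data with any number of droplets. That result is in the spirit of the analysis of dilute systems in \cite{AF}, but it allows an arbitrary background interface. Our exponent $\gamma$ is not explicit, and coalescence and pinch-off are not covered.

Section~\ref{sec2} fixes the notation and the class of singular flows. Section~\ref{sec3} introduces the relative energy and the height function, and Section~\ref{sec4} contains the estimate at unit scale. The error estimate is proved in Section~\ref{sec5}. Section~\ref{sec6} treats the extinction of small droplets.

\section{Notation and preliminaries}\label{sec2}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\D)$. Solutions of \eqref{CH} are weak solutions with $u\in C([0,T];H^1)\cap L^2(0,T;H^3)$ and $\partial_tu\in L^2(0,T;(H^1)')$. They satisfy
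\begin{equation}\label{energy}
\frac d{dt}E_\eps(u)=-\|\nabla w\|^2-(\nabla w,\nabla p),\qquad E_\eps(u)=\int_\D\frac\eps2|\nabla u|^2+\frac{F(u)}\eps\,dx .
\end{equation}
Let $\psi(r)=\int_0^r\sqrt{2F}$, so that $\psi(\pm1)=\pm\sigma$. Put $\chi=1$ where $u\ge0$ and $\chi=-1$ elsewhere, and let $q=F(u)^{1/2}+F(u)$ and $\omega=\int_\D q$. Then
\begin{equation}\label{elem}
|u-\chi|^2\le4F(u),\qquad|u-\chi|+|\psi(u)-\sigma\chi|\le Cq .
\end{equation}

An \emph{interface} is a nonempty compact hypersurface $\Gamma\subset\D$ separating two open sets $\{\ub=1\}$ and $\{\ub=-1\}$. The signed distance $s$ is negative in $\{\ub=1\}$. Near $\Gamma$ we put $\nu=\nabla s$ and extend functions on $\Gamma$ constantly along normals. For $M\geq 1$ we call $\Gamma$ \emph{$(\rho,M)$-regular} if $\operatorname{dist}(\Gamma,\partial\D)\ge4\rho$ and $s$ is of class $C^7$ on $\{|s|<4\rho\}$, with $|\nabla^ks|\le M\rho^{1-k}$ there for $2\le k\le7$.

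A \emph{classical solution} of \eqref{MS} is continuous in $C^7$ and smooth after its initial time. It satisfies
\begin{equation}\label{MSweak}
\langle\partial_t\ub,\varphi\rangle=2\int_\Gamma V\varphi=-(\nabla\wb,\nabla\varphi),\qquad\frac d{dt}2\sigma|\Gamma|=-\|\nabla\wb\|^2 .
\end{equation}
A dot denotes the time derivative along normal trajectories.

\begin{definition}\label{def}
A family of interfaces $\Gamma(t)$ is a \emph{flow with extinction times} $T_1<\dots<T_N$ in $(0,T)$ if, with $T_0=0$, it is a classical solution on each $[T_{i-1},T_i)$ and on $[T_N,T]$, and
\[
\ub(t)\to\ub(T_i)\text{ in }L^1,\qquad|\Gamma(t)|\to|\Gamma(T_i)|\qquad\text{as }t\uparrow T_i .
\]
The time $T_i$ is of \emph{Type~I} if there are $c>0$ and $M\geq1$ such that, for $t\in[T_{i-1},T_i)$, the interface $\Gamma(t)$ is $(c(T_i-t)^{1/3},M)$-regular and $|\Gamma(t)|-|\Gamma(T_i)|\le M(T_i-t)^{(d-1)/3}$.
\end{definition}

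\emph{Rescaling by $\rho\le1$} means passing to $u(\rho x,\rho^3t)$ on $\D/\rho$, multiplying $w,p,\wb$ by $\rho$, and replacing $\eps$ by $\eps/\rho$. Both equations are invariant. Energies, areas and $\int\|\nabla p\|^2dt$ are multiplied by $\rho^{1-d}$, and $\omega$ by $\rho^{-d}$. A $(\rho,M)$-regular interface becomes $(1,M)$-regular.

Until the end of Section~\ref{sec4}, constants depend only on $M$ and on the original domain. In particular they are independent of $\rho$, $\eps$ and $|\Gamma|$. For a $(1,M)$-regular interface let $U=\{|s|<1\}$. We use normal coordinates $(y,s)$ on $U$, with $dx=j\,dy\,ds$. The Jacobian $j$ is bounded above and below, and the sets $\Gamma\cap B_r(y)$, $r\le2$, are uniformly bi-Lipschitz to discs.

\begin{lemma}\label{ref}
Let $\Gamma(t)$ be a $(1,M)$-regular classical solution. Then $\wb$ and $\partial_t\wb$ are bounded. On each side of $\Gamma$ in $U$, $\wb$ is bounded in $C^4$ and $\partial_t\wb$ in $C^1$. Moreover $\|V\|_{C^3}+|\dot V|\le C$, and $\mathcal V(y)=\sup_{\Gamma\cap B_{1/2}(y)}|V|$ satisfies
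\begin{equation}\label{V4}
\int_\Gamma\mathcal V^4\le C\|\nabla\wb\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
The maximum principle and local Schauder estimates bound $\wb$ in $L^\infty$ and, near $\Gamma$, in $C^{4,1/2}$ on each side. Hence $V$ is bounded in $C^{3,1/2}$. The function $\partial_t\wb$ is harmonic off $\Gamma$, satisfies the Neumann condition, and has one-sided traces given by
\begin{equation}\label{Hdot}
\partial_t\wb+V\partial_\nu\wb=\sigma\dot H=-\sigma(\Delta_\Gamma V+|\nabla^2s|^2V).
\end{equation}
The same argument therefore bounds $\partial_t\wb$, and then $\dot V$. Since $d\le4$, interpolation on each side of $\Gamma$ in $B_1(y)$ gives $\|\nabla\wb\|_{L^\infty}^2\le C\|\nabla\wb\|_{L^2}\|\nabla\wb\|_{C^2}$. Thus $\mathcal V(y)^4\le C\|\nabla\wb\|^2_{L^2(B_1(y))}$, and we integrate in $y$.
\end{proof}

\section{The relative energy and the height function}\label{sec3}
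Let $\Gamma$ be $(1,M)$-regular. Fix an even function $\zeta\in C_c^\infty((-1,1);[0,1])$ with $\zeta=1$ on $[-\frac12,\frac12]$. Put $\eta(s)=(1-s^2)\zeta(s)$ and $\xi=\eta(s)\nu$. With
\[
e=u-\ub,\qquad a=\sqrt\eps\,\nabla u,\qquad b=\sqrt{2F(u)/\eps},
\]
we have $\nabla\psi(u)=ba$. Define
\[
\ee=\tfrac12(|a|^2+b^2)+b\,a\cdot\xi,\qquad\mathcal E=\int_\D\ee,\qquad\mathcal B=\int_\D\min(|s|,1)|e|,\qquad\F=\mathcal E+\mathcal B .
\]
Since $\ee=\frac\eta2|a+b\nu|^2+\frac{1-\eta}2(|a|^2+b^2)$,
\begin{equation}\label{coer}
\min(s^2,1)(|a|^2+b^2)\le2\ee\ \text{ in }\D,\qquad|a+b\nu|^2\le4\ee\ \text{ in }U .
\end{equation}
Integration by parts gives
\begin{equation}\label{Eid}
\mathcal E=E_\eps(u)-2\sigma|\Gamma|-\int_\D(\psi(u)-\sigma\ub)\dv\xi .
\end{equation}
For a $(\rho,M)$-regular interface, $\mathcal E_\rho$ and $\F_\rho$ denote these quantities after rescaling by $\rho$.

\begin{lemma}\label{comp}
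Let $\Gamma$ be $(\rho,M)$-regular with $\rho\le1$. Then
\begin{gather}
\F_{\rho/2}\le C\F_\rho,\qquad\F_\rho\le C\rho^{-d}(\N+\omega),\label{c1}\\
E_\eps(u)\ge2\sigma|\Gamma|-C\rho^{-1}(\|e\|_{L^1}+\omega),\label{c2}\\
\N\le C(1+|\Gamma|)\F_\rho^{1/2}+C\rho^{-1}\omega\qquad\text{if }\F_\rho\le1.\label{c3}
\end{gather}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{coer} and $|\eta(2s)-\eta(s)|\le C\min(s^2,1)$. By \eqref{Eid} and \eqref{elem},
\[
\big|E_\eps(u)-2\sigma|\Gamma|-\rho^{d-1}\mathcal E_\rho\big|\le C\rho^{-1}(\|e\|_{L^1}+\omega).
\]
This gives the rest of \eqref{c1}, and also \eqref{c2}. Splitting $\D$ at $|s|=\rho\F_\rho^{1/2}$ yields $\|e\|_{L^1}\le C\rho(1+|\Gamma|)\F_\rho^{1/2}+C\omega$, and \eqref{c3} follows.
\end{proof}

\subsection{The height function}
From here to the end of Section~\ref{sec4} we work in rescaled variables and assume that
\begin{equation}\label{H}
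\Gamma\text{ is $(1,M)$-regular},\qquad\F\le\lambda,\qquad\omega\le\lambda^{3/2}.
\end{equation}
Let $\delta=L\lambda^{1/2}$. The constant $L\ge1$ is fixed in Lemma~\ref{col}, and $\lambda$ is then taken small enough. The function
\[
\mu=\ee+\min(|s|,1)|e|+q/\delta
\]
has integral at most $2\lambda$. For $y\in\Gamma$ and $r=1,2,3$ put
\[
D^r_y=\Gamma\cap B_{r\delta}(y),\qquad\langle f\rangle_{y,r}=\avg_{D^r_y}\int_{-1}^1f\,ds,\qquad\kappa(y)^2=\langle\mu\rangle_{y,3}.
\]
By Fubini's theorem, for $f\geq0$ the integrals $\int_Uf$ and $\int_\Gamma\langle f\rangle_{y,r}\,dy$ are comparable. We use this repeatedly. In particular,
\begin{equation}\label{kappa}
\int_\Gamma\kappa^2\le C\lambda,\qquad\kappa^2\le C\lambda\delta^{1-d}\le CL^{-2}.
\end{equation}
The last inequality uses $d\le3$.

\begin{lemma}\label{col}
If $L$ is large enough, then for each $y\in\Gamma$ there is a number $s_y$ such that, with $u_y=\sgn(s_y-s)$ and $\kappa=\kappa(y)$,
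\[
\langle|u-u_y|\rangle_{y,3}\le C\delta\kappa,\qquad\big|s_y^2-\langle|s||e|\rangle_{y,3}\big|\le C\delta\kappa^2,\qquad|s_y|\le C\kappa\le\tfrac14 .
\]
\end{lemma}
\begin{proof}
The constants in this proof do not depend on $L$. Let $v=\psi(u)/\sigma$, and let $\bar v(s)$ be its average over $D^3_y$ at height $s$. By \eqref{coer}, the tangential gradient of $v$ is at most $Cb\,\ee^{1/2}$, and $\partial_sv\le\ee/\sigma$. Poincar\'e's inequality on $D_y^3$ and \eqref{elem} give
\[
\big||\bar v(s)|-1\big|+\avg_{D^3_y}|u-\bar v(s)|\le C\Theta(s),\qquad\Theta=\avg_{D^3_y}(\delta b\,\ee^{1/2}+q).
\]
Also $\int_{-1}^1(\bar v')_+\le C\kappa^2\le\frac12$ for large $L$.

Let $s_y=\sup(\{s\in(-1,1):\bar v(s)\ge0\}\cup\{-1\})$. Then $\bar v<0$ above $s_y$ and $\bar v\ge-\frac12$ below $s_y$. Hence $|\bar v-u_y|\le3||\bar v|-1|$, and
\[
\avg_{D^3_y}|u-u_y|\le C\Theta(s).
\]
Since $b^2\le2\ee-2\eta\,\partial_s\psi(u)$ and $|\psi(u)|\le C(1+q)$, an integration by parts in $s$ gives $\langle b^2\rangle_{y,3}\le C$. Therefore $\int\Theta\,ds\le C\delta\kappa$, which is the first claim. By \eqref{coer}, $\int|s|\Theta\,ds\le C\delta\kappa^2$. The second claim follows because $\int|s||u_y-\ub|\,ds=s_y^2$. The third follows from the second and \eqref{kappa}.
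\end{proof}

Choose a smooth $\varrho\ge0$ that vanishes on $[1,\infty)$ and has $\int_{\mathbb R^{d-1}}\varrho(|x|^2)dx=1$. Define the symmetric operator
\[
\M m(y)=\delta^{1-d}\int_\Gamma\varrho(|y-y'|^2/\delta^2)\,m(y')\,dy' .
\]
Writing $\Gamma$ as a graph over its tangent plane at $y$ shows that $|\M1-1|\le C\delta$ and $|\nabla_\Gamma\M1|\le C$.

For $r=2,3$ we call a function $m$ on $\Gamma$ \emph{$r$-flat} if for each $y$ there is a number $m_y$ with
\[
|m_y|\le C\kappa(y),\qquad\avg_{D^r_y}|m-m_y|\le C\delta\kappa(y).
\]
Writing $m=(m-m_y)+m_y$, we then obtain
\begin{equation}\label{flat}
|\M m-m_y|\le C\delta\kappa(y),\qquad|\M m|+|\nabla_\Gamma\M m|\le C\kappa(y)\qquad\text{on }D^{r-1}_y .
\end{equation}
The height and the mollified height are
\[
h=\frac12\int_{-1}^1\zeta e\,ds,\qquad g=\M h .
\]
By Lemma~\ref{col}, $h$ is $3$-flat with $m_y=s_y$. Put $u_g=\sgn(g-s)$ and $e_g=u_g-\ub$ in $U$. Then $|g|\le\frac12$, and
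\begin{equation}\label{g}
\begin{gathered}
|g-s_y|\le C\delta\kappa(y),\qquad|g|+|\nabla_\Gamma g|\le C\kappa(y)\qquad\text{on }D^2_y,\\
\langle|u-u_g|\rangle_{y,2}\le C\delta\kappa(y),\qquad\langle|e|\rangle_{y,2}\le C\kappa(y).
\end{gathered}
\end{equation}

\begin{lemma}\label{weak}
The quantity $\W=\int_\Gamma g^2$ satisfies
\[
\W\le C(\mathcal B+\lambda^{3/2}),\qquad\mathcal B+\int_U|g||e|\le C(\W+\lambda^{3/2}).
\]
\end{lemma}
\begin{proof}
Lemma~\ref{col} and \eqref{g} give
\[
\big|g(y)^2-\langle|s||e|\rangle_{y,3}\big|\le C\delta\kappa(y)^2,\qquad\langle|g||e|\rangle_{y,1}\le Cg(y)^2+C\delta^2\kappa(y)^2 .
\]
We integrate in $y$ and use $\delta\lambda=L\lambda^{3/2}$. It remains to show that $\int_{\D\setminus U}|e|\le C\lambda^{3/2}$.

By \eqref{coer} and \eqref{elem}, the function $v=(1-\zeta(s))|\psi(u)-\sigma\ub|$ has $W^{1,1}$-norm at most $C\lambda$. The constant of the embedding $W^{1,1}\subset L^{d/(d-1)}$ stays bounded when the domain is dilated by $1/\rho\ge1$. Since $v\ge\sigma$ on $\{\chi\ne\ub\}\setminus U$, this set has measure at most $C\lambda^{d/(d-1)}\le C\lambda^{3/2}$. We conclude with \eqref{elem} and \eqref{H}.
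\end{proof}

\section{Estimates at unit length scale}\label{sec4}
We now let $\Gamma(t)$ be a classical solution and assume \eqref{H} on a time interval, with $\lambda$ fixed. All identities hold for almost every $t$. We begin with an approximate Gibbs--Thomson law.

\begin{lemma}\label{GT}
For $\varphi\in C^2(\Gamma)$ let $X=\zeta\varphi\nu$ and $Y=\zeta(\varphi\Delta s\,\nu-\nabla\varphi)$. Then
\[
\Big|\int u\dv((w-\wb)X)-\int e\,\big(\sigma\dv Y-\dv(\wb X)\big)\Big|\le C\|\varphi\|_{C^2}\int_{\operatorname{supp}X}\mu .
\]
\end{lemma}
\begin{proof}
The tensor $S=\frac12(|a|^2+b^2)I-a\otimes a$ satisfies $\dv S=w\nabla u$, so $\int u\dv(wX)=\int S:\nabla X$. With $\tilde a=a+b\nu$, we have for $|s|\le\frac12$
\[
S:\nabla X+\nabla\psi(u)\cdot Y=\tfrac12|\tilde a|^2\varphi\Delta s-(\tilde a\cdot\nu)(\tilde a\cdot\nabla\varphi)-\varphi\,\tilde a\cdot\nabla^2s\,\tilde a .
\]
By \eqref{coer}, the left-hand side is $O(\|\varphi\|_{C^1}\ee)$, both there and for $|s|\ge\frac12$. Together with \eqref{elem}, this shows that $\int u\dv(wX)=\sigma\int u\dv Y$ up to the stated error. Now subtract the identity
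\[
\int\ub\dv(\wb X)=2\sigma\int_\Gamma H\varphi=\sigma\int\ub\dv Y.\qedhere
\]
\end{proof}

The gradient of $\wb$ jumps across $\Gamma$. We move this jump to the graph of $g$ by setting
\[
P=\zeta V(|s-g|-|s|),\qquad z=w-\wb-P,\qquad B=\zeta V\nu .
\]
We have $\partial_ts=-V$. The extension of a function $m$ on $\Gamma$ has time derivative $\dot m+O(|\nabla_\Gamma m|)$ in $U$. Hence
\begin{equation}\label{P}
\begin{gathered}
\nabla P=-e_gB+\mathsf r_1,\qquad\partial_tP=\zeta V^2e_g+\zeta Vu_g\dot g+\mathsf r_2,\\
|P|\le C|g|,\qquad|\mathsf r_1|+|\mathsf r_2|\le C(|g|+|\nabla_\Gamma g|).
\end{gathered}
\end{equation}
Note that $\zeta=1$ on the support of $e_g$.

\begin{lemma}\label{aux}
We have
\begin{equation}\label{zL2}
\|z\|_{L^2(U)}\le C(\|\nabla z\|+\lambda^{1/2}).
\end{equation}
Moreover, every $2$-flat function $m$ satisfies
\begin{equation}\label{gdot}
\Big|\int_\Gamma\dot g\,m\Big|\le C\lambda^{1/2}(\|\nabla z\|+\|\nabla p\|)+C\lambda .
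\end{equation}
\end{lemma}
\begin{proof}
Let $U_y$ be the part of $U$ over $\Gamma\cap B_1(y)$, let $z_y$ be the mean of $z$ on $U_y$, and put $\beta(y)^2=\int_{\Gamma\cap B_2(y)}\kappa^2$. By \eqref{kappa} and \eqref{g},
\[
\int_{U_y}(|e|+|g|+\mu)\le C\beta(y)\le C\lambda^{1/2},\qquad\int_\Gamma\beta^2\le C\lambda,\qquad\|u\|_{L^2(U_y)}\le C .
\]
Take $\varphi$ supported in $B_1(y)$ with $\int_\Gamma\varphi=1$ and $\|\varphi\|_{C^2}\le C$, and let $X=\zeta\varphi\nu$. Since $|\dv(PX)|\le C(|e_g|+|g|)$, Lemma~\ref{GT} gives $|\int u\dv(zX)|\le C\beta(y)$. Also $\int u\dv X=2+O(\beta(y))\ge1$. By Poincar\'e's inequality,
\[
|z_y|\le\Big|\int u\dv(zX)\Big|+\Big|\int u\dv((z-z_y)X)\Big|\le C\beta(y)+C\|\nabla z\|_{L^2(U_y)} .
\]
The same bound then holds for $\|z\|_{L^2(U_y)}$. Squaring and integrating in $y$ proves \eqref{zL2}.

For \eqref{gdot} write $\dot g=\dot\M h+\M\dot h$. Along normal trajectories, $|y-y'|^2$ and the area element have bounded logarithmic derivatives. So the kernel of $\dot\M$ is bounded by $C\delta^{1-d}$ and supported in $|y-y'|\le\delta$. Thus $|\dot\M h|\le C\kappa(y)$ on $D^1_y$, and $\int_\Gamma|\dot\M h||m|\le C\lambda$.

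Next let $m^*=\M m$ at the given time, and transport it to nearby times along normal trajectories. Then $\int_\Gamma hm^*=\frac12\int_\D e\Psi$ with $\Psi=\zeta m^*/j$. Differentiating and using \eqref{CH} and \eqref{MSweak}, we obtain
\[
\int_\Gamma\dot h\,m^*=-\frac12\big(\nabla(z+P+p),\nabla\Psi\big)+\frac12\int_\D e\,\partial_t\Psi-\int_\Gamma hm^*HV .
\]
By \eqref{flat}, $|m^*|+|\nabla\Psi|+|\partial_t\Psi|\le C\kappa(y)$ over $D^1_y$. In particular $\|\nabla\Psi\|^2\le C\lambda$. By \eqref{g} and \eqref{P}, $\langle|e|+|\nabla P|\rangle_{y,1}\le C\kappa(y)$. Hence the terms containing $P$, $e$ and $h$ are at most $C\int_\Gamma\kappa^2\le C\lambda$.
\end{proof}

\begin{lemma}\label{diss}
The functional $\mathcal G=E_\eps(u)-2\sigma|\Gamma|-\int_\D(\wb+P)e$ satisfies
\[
\frac{d\mathcal G}{dt}\le-\frac12\|\nabla z\|^2+C(1+\|\nabla\wb\|)\lambda+C\|\nabla p\|^2 .
\]
\end{lemma}
\begin{proof}
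Put $e_w=w-\wb=z+P$. By \eqref{CH}, \eqref{energy} and \eqref{MSweak},
\[
\frac{d\mathcal G}{dt}=-(\nabla z,\nabla e_w)-(\nabla\wb,\nabla e_w)-(\nabla z,\nabla p)-\int e\,\partial_t(\wb+P).
\]
Moreover,
\[
-(\nabla\wb,\nabla e_w)=2\int_\Gamma Ve_w=\int u\dv(e_wB)-\int e\dv(e_wB).
\]
We apply Lemma~\ref{GT} with $\varphi=V$ to the first integral on the right. Using \eqref{P}, we arrive at
\[
\frac{d\mathcal G}{dt}\le-\|\nabla z\|^2-(\nabla z,\nabla p)+I_1+I_2+I_3+I_4+C\lambda,
\]
where
\begin{align*}
I_1&=-(\nabla z,(u-u_g)B+\mathsf r_1),&I_2&=-\int ez\dv B,\\
I_3&=-\int e\,(\partial_tP+\dv(PB)),&I_4&=\int e\,\big(\sigma\dv Y-\partial_t\wb-\dv(\wb B)\big).
\end{align*}

By \eqref{elem}, $|u-u_g|^2\le C(|u-u_g|+q)$. Hence \eqref{g}, \eqref{kappa} and \eqref{V4} give
\[
\|(u-u_g)V\|^2_{L^2(U)}\le C\delta\int_\Gamma\mathcal V^2\kappa\le C\delta\lambda^{1/2}\|\nabla\wb\|\le C\lambda\|\nabla\wb\| .
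\]
Put $K_0=\lambda^{1/2}(1+\|\nabla\wb\|)^{1/2}$. Since $\|\mathsf r_1\|^2\le C\lambda$, we get $|I_1|\le CK_0\|\nabla z\|$.

In $I_2$ we write $e=(u-u_g)+e_g$ and use $|\dv B|\le C|V|$. The part with $e_g$ is at most $C\int_\Gamma|g|\sup_{|s|<1}|z|\le C\lambda^{1/2}\|z\|_{H^1(U)}$. So \eqref{zL2} gives $|I_2|\le CK_0(\|\nabla z\|+\lambda^{1/2})$.

In $I_3$ the terms containing $e_g$ cancel, by \eqref{P}. Together with \eqref{g}, this leaves
\[
I_3=-\int_\Gamma\dot g\,m+O(\lambda),\qquad m=V\int_{-1}^1\zeta u_ge\,j\,ds .
\]
We have $u_ge-u_y(u_y-\ub)=u_g(u-u_y)+(u_g-u_y)(u_y-\ub)$, and $Vj$ is Lipschitz. Therefore $m$ is $2$-flat, with
\[
m_y=V(y)\int_{-1}^1u_y(u_y-\ub)j(y,s)\,ds,
\]
and \eqref{gdot} bounds $I_3$.

The bracket in $I_4$ is bounded, and it is Lipschitz on each side of $\Gamma$ in $U$ by Lemma~\ref{ref}. On $\Gamma$,
\[
\dv Y=(H^2-|\nabla^2s|^2)V-\Delta_\Gamma V,\qquad\wb\dv B=\sigma H^2V .
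\]
By \eqref{Hdot}, both traces of the bracket vanish. Thus $|I_4|\le C\mathcal B\le C\lambda$. Young's inequality completes the proof.
\end{proof}

The next lemma removes the a priori assumption $\F\le\lambda$.

\begin{lemma}\label{step}
There is $c_0\in(0,1)$, depending only on $M$ and the original domain, with the following property. Let $\Gamma$ be a $(1,M)$-regular classical solution on $[t_0,t_1]$ and let $0<\lambda\le c_0$. Suppose that $\omega\le\lambda^{3/2}$ on $[t_0,t_1]$ and
\[
\int_{t_0}^{t_1}(1+\|\nabla\wb\|^2)\,dt\le c_0,\qquad\F(t_0)+\int_{t_0}^{t_1}\|\nabla p\|^2dt\le c_0\lambda .
\]
Then $\F\le\lambda$ on $[t_0,t_1]$.
\end{lemma}
\begin{proof}
Consider the maximal interval $[t_0,t_*]$ on which $\F\le\lambda$. By \eqref{Eid},
\[
\mathcal G-\mathcal E=\int(\psi(u)-\sigma u)\dv\xi+\int e\,(\sigma\dv\xi-\wb)-\int eP .
\]
Here $|\sigma\dv\xi-\wb|\le C\min(|s|,1)$. So Lemma~\ref{weak} gives $|\mathcal G-\mathcal E|\le C(\W+\lambda^{3/2})$. For a sufficiently large constant $K$, the functional $\mathcal H=\mathcal G+K\W$ therefore satisfies
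\[
\F-C\lambda^{3/2}\le\mathcal H\le C\F+C\lambda^{3/2}.
\]
The function $g$ is $2$-flat by \eqref{g}, so \eqref{gdot} bounds $\frac d{dt}\W=\int_\Gamma(2\dot gg+HVg^2)$. Combining this with Lemma~\ref{diss},
\[
\frac{d\mathcal H}{dt}\le C(1+\|\nabla\wb\|^2)\lambda+C\|\nabla p\|^2 .
\]
Thus $\F\le C(c_0+c_0^{1/2})\lambda\le\lambda/2$ on $[t_0,t_*]$ if $c_0$ is small. Since $\F$ is continuous in time, $t_*=t_1$.
\end{proof}

\section{Error estimate past the extinction times}\label{sec5}
We return to the original variables and put $\R=\int_0^T\|\nabla p\|^2dt$. Constants may now depend on the limit flow.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, and let $\Gamma$ be a flow with finitely many extinction times in $(0,T)$. Let $u$ solve \eqref{CH}, with $\eps,\N(0),\R\le1$.
\begin{enumerate}
\item[(i)] $\sup_{[0,T]}\N\to0$ as $\eps+\N(0)+\R\to0$.
\item[(ii)] If all extinction times are of Type~I, there are $C,\gamma>0$, depending only on $\D$ and the flow, such that
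\[
\sup_{t\in[0,T]}\Big(\|u(t)-\ub(t)\|_{L^1(\D)}+\big|E_\eps(u(t))-2\sigma|\Gamma(t)|\big|\Big)\le C(\eps+\N(0)+\R)^\gamma .
\]
\end{enumerate}
\end{theorem}

\begin{rem}
The usual $\tanh$ profile gives $\N(0)\le C\eps$, and hence the rate $\eps^\gamma$ when $p=0$. Part (i) needs only convergence on smooth intervals and Step~2 below. The scale-invariant constant of Lemma~\ref{step} is what gives (ii). In the plane, the radius of a vanishing circle obeys $R^3|\log R|\asymp T_i-t$ already in the radial case. This misses the Type~I condition by a logarithm, so for such flows we claim only (i).
\end{rem}

\begin{proof}
By \eqref{energy}, $E_\eps(u(t))\le E_\eps(u(t'))+\R$ for $t'\le t$. The quantities $E_\eps(u)$, $\N$ and $\int_0^T\|\nabla w\|^2dt$ are bounded, and $\omega_*:=\sup_t\omega\le C\eps^{1/2}$.

\emph{Step 1: one scale.} Let the flow be classical and $(\rho,M)$-regular on $[t',t'']$, with $\rho\le1$. After rescaling, the integral of $1+\|\nabla\wb\|^2$ over this interval equals
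\[
Q=\rho^{-3}(t''-t')+2\sigma\rho^{1-d}\big(|\Gamma(t')|-|\Gamma(t'')|\big).
\]
Let $\Lambda=2/c_0$, and let $n\ge Q/c_0$ be an integer. Split the interval into $n$ pieces that contribute equally to $Q$. Apply Lemma~\ref{step} on the $k$-th piece with $\lambda=\Lambda^k\alpha$, where
\[
\alpha=\F_\rho(t')+\rho^{1-d}\R+(\rho^{-d}\omega_*)^{2/3}.
\]
We obtain
\begin{equation}\label{iter}
\sup_{[t',t'']}\F_\rho\le\Lambda^n\alpha\qquad\text{provided that }\Lambda^n\alpha\le c_0 .
\end{equation}
By Lemma~\ref{comp}, on every compact interval where the flow is classical,
\begin{equation}\label{smooth}
\sup_{[t',t'']}\N\le C\big(\N(t')+\R+\eps^{1/3}\big)^{1/2},
\end{equation}
with $C$ depending on the interval. If the proviso in \eqref{iter} fails, \eqref{smooth} holds because $\N$ is bounded.

\emph{Step 2: crossing $T_i$.} We claim that, for $T_{i-1}\le t'\le t\le T_i$,
\begin{equation}\label{cross}
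\N(t)\le C\Big(\N(t')+(T_i-t')^{1/4}+|\Gamma(t')|-|\Gamma(T_i)|+\R+\eps^{1/2}\Big).
\end{equation}
The function $u$ lies within $C\omega_*$, in $L^1$, of $\psi(u)/\sigma$, which is bounded in $W^{1,1}$. Mollify at scale $\ell$ outside a boundary layer of width $\ell$, and use $\partial_tu=\Delta(w+p)$. This gives
\[
\|u(t)-u(t')\|_{L^1}\le C\big(\ell+\omega_*+\ell^{-1}(t-t')^{1/2}\big).
\]
The same bound holds for $\ub$. The choice $\ell=(T_i-t')^{1/4}$ proves the $L^1$ part of \eqref{cross}. For the energy part, note that
\[
E_\eps(u(T_i))-\R\le E_\eps(u(t))\le E_\eps(u(t'))+\R,\qquad|\Gamma(T_i)|\le|\Gamma(t)|\le|\Gamma(t')|,
\]
and apply \eqref{c2} to the regular interface $\Gamma(T_i)$.

Part (i) follows by induction on $i$: use \eqref{smooth} on $[T_{i-1},t']$, use \eqref{cross} on $[t',T_i]$, and finally let $t'\uparrow T_i$.

\emph{Step 3: Type~I times.} Put $t_k=T_i-8^{-k}(T_i-T_{i-1})$ and $\rho_k=2^{-k}\rho_0$. For small $\rho_0$, the flow is $(\rho_k,M)$-regular on $[t_k,t_{k+1}]$. The corresponding numbers $Q$ are bounded uniformly in $k$, by the area condition in Definition~\ref{def}. So one integer $n$ serves for all $k$. Let
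\[
\alpha_0=C\big(\N(T_{i-1})+\R+\eps^{1/3}\big),
\]
with $C$ so large that $\alpha_0$ dominates the quantity $\alpha$ of Step~1 for $k=0$. Passing from $\rho_k$ to $\rho_{k+1}$ multiplies $\F_\rho$ by at most a constant, by \eqref{c1}. It multiplies the other two terms of $\alpha$ by at most $4$. By induction and \eqref{iter}, there is $\Lambda_1\ge4$ such that
\[
\sup_{[t_k,t_{k+1}]}\F_{\rho_k}\le\Lambda_1^{k+1}\alpha_0\qquad\text{as long as }\Lambda_1^{k+1}\alpha_0\le c_0 .
\]
We may assume that $\alpha_0$ is small. Let $J$ be the largest integer with $\Lambda_1^J\le\alpha_0^{-1/2}$. Then $2^J\le\alpha_0^{-1/4}$, and \eqref{c3} gives $\N\le C\alpha_0^{1/4}$ on $[T_{i-1},t_J]$. Also
\[
2^{-J}\le C\alpha_0^\theta,\qquad\theta=\frac{\log2}{2\log\Lambda_1}\le\frac14 .
\]
Now \eqref{cross} with $t'=t_J$ yields
\[
\sup_{[T_{i-1},T_i]}\N\le C\big(\alpha_0^{1/4}+2^{-3J/4}+2^{-(d-1)J}\big)\le C\alpha_0^{3\theta/4}.
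\]
Induction on $i$, and \eqref{smooth} on $[T_N,T]$, prove (ii).
\end{proof}

Noise can be removed by subtraction, as in \cite{DPD}.

\begin{corollary}
In the setting of Theorem~\ref{main}\,(ii), let $\mathbf W$ be a Wiener process with values in $\{v\in H^3(\D):\partial_nv=0\}$, and let $\beta>3/2$. Let $u$ solve $du=\Delta w\,dt+\eps^\beta d\mathbf W$, with $w$ as in \eqref{CH}, Neumann conditions, and deterministic initial data such that $\N(0)\le1$. Then for small $\eps$,
\[
\sup_{[0,T]}\|u-\ub\|_{L^1}\le C\big(\N(0)+\eps+\eps^{\beta-3/2}\big)^\gamma
\]
with probability at least $1-C\exp(-c\eps^{3/2-\beta})$.
\end{corollary}
\begin{proof}
Put $\tilde u=\eps^\beta\mathbf W$ and $\hat u=u-\tilde u$. Then $\hat u$, with its potential $\hat w$, solves \eqref{CH} with
\[
p=-\eps\Delta\tilde u+\eps^{-1}\big(F'(\hat u+\tilde u)-F'(\hat u)\big).
\]
By Fernique's theorem, $\sup_t\|\tilde u\|^2_{H^3}\le\eps^{\beta+3/2}$ with the stated probability. Expanding $(\nabla\hat w,\nabla\hat u)$ gives $\|\hat u\nabla\hat u\|^2\le\|\nabla\hat u\|^2+\eps^2\|\nabla\hat w\|^2$. Since $H^3\subset W^{1,\infty}$, on this event
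\[
\|\nabla p\|^2\le C\eps^{\beta-3/2}\big(1+E_\eps(\hat u)+\eps^3\|\nabla\hat w\|^2\big).
\]
By \eqref{energy} and Gronwall's lemma, $\R\le C\eps^{\beta-3/2}$. Now apply Theorem~\ref{main} to $\hat u$.
\end{proof}

\section{Extinction of small droplets}\label{sec6}
In this section $d=3$. We use the classical theory of \eqref{MS} in the following form. Let $h^{m+\alpha}$ be the little H\"older spaces and $\|\cdot\|_m$ the $C^{m,\alpha}$-norm.

\begin{itemize}
\item[(S1)] An interface of class $h^{8+\alpha}$ generates a unique solution that is continuous in $h^{8+\alpha}$ and smooth for positive times. It continues as long as its $C^{8,\alpha}$-norm stays bounded and its reach and distance from $\partial\D$ stay bounded below.
\item[(S2)] For normal graphs over a smooth surface, the flow takes the form $\partial_tk=\mathcal P(k)$. This holds in $\D$, and also in $\mathbb R^3$ with decaying potential. The map $\mathcal P$ is smooth from a neighborhood of $0$ in $h^{8+\alpha}$ to $h^{5+\alpha}$. The operator $\mathcal L=\mathcal P'(0)$ generates an analytic semigroup. If $\partial_tk=\mathcal Lk+f+f'$, then for $t\le\tau$
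\begin{equation}\label{MR}
\|k(t)-e^{t\mathcal L}k(0)\|_8\le C_\tau\Big(\sup_{[0,t]}\|f\|_5+t^{1/3}\sup_{[0,t]}\|f'\|_6\Big).
\end{equation}
\end{itemize}
We refer to \cite{ES1,ES2} for the flow, and to \cite{Lun} for maximal regularity and persistence of regularity. The papers \cite{ES1,ES2} work with H\"older spaces of lower order. The Schauder estimates and the symbol calculus on which they rest hold at every order. These facts were not used in the preceding sections.

\begin{theorem}\label{round}
Let $\Sigma^*\subset\D$ be a smooth interface, and let $x_1,\dots,x_n\in\D\setminus\Sigma^*$ be distinct points. There are $\vartheta_0,r_0,T>0$ with the following property. Let $\Gamma(0)$ be the union of a normal graph $k_0$ over $\Sigma^*$ and of the surfaces
\[
\{y_i+r_i(1+k_i(\theta))\theta:\theta\in\mathbb S^2\},\qquad|y_i-x_i|\le r_0,\quad0<r_i\le r_0,
\]
where $k_0,\dots,k_n$ are smooth with $C^9$-norm at most $\vartheta_0$. Then $\Gamma(0)$ generates a flow on $[0,T]$ with at most $n$ extinction times, all of Type~I. The $i$-th droplet disappears before $T$, at a time comparable to $r_i^3$. After rescaling, it converges to a sphere in $C^8$. In particular, Theorem~\ref{main}\,(ii) applies.
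\end{theorem}

\begin{proof}
We first derive a priori estimates, under the following hypothesis with a small fixed $\vartheta_1$. The large part $\Sigma(t)$ is a graph over $\Sigma^*$ with $\|k_0\|_8\le\vartheta_1$. Each surviving droplet has the form $\{x+R(1+k)\theta\}$, with $|x-x_i|\le4r_0$, $R\le r_0$ and $\|k\|_8\le\vartheta_1$. The estimates will improve this hypothesis, so it persists by continuity.

\emph{Step 1: decoupling.} Let $w_0$ be the potential in \eqref{MS} for $\Sigma(t)$ alone; it is bounded. Let $G_i$ be the Green function of $\D\setminus\Sigma(t)$, with Dirichlet conditions on $\Sigma(t)$, Neumann conditions on $\partial\D$, and pole at the center of the $i$-th droplet. It differs from the Newtonian kernel by a bounded function. On that droplet, $|\wb-w_0|\le C/R\le CG_i$. By the maximum principle,
\[
|\wb-w_0|\le C\sum_iG_i\qquad\text{outside the droplets}.
\]
Hence $\wb$ is bounded at any fixed distance from the points $x_i$, uniformly in the radii.

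The function $\wb-w_0$ vanishes on $\Sigma(t)$ and is harmonic on both sides. Schauder estimates give
\[
\partial_tk_0=\mathcal P(k_0)+f_0,\qquad\|f_0\|_6\le C .
\]
We apply \eqref{MR} with $f'=\mathcal P(0)+f_0$ and with $f$ the quadratic remainder of $\mathcal P$. This gives $\|k_0\|_8\le C(\vartheta_0+t^{1/3})\le\vartheta_1/2$ on $[0,T]$, if $\vartheta_0$ and $T$ are small.

Now consider one droplet. After changing the signs of $\ub$ and $\wb$ if necessary, it belongs to $\{\ub=1\}$. Let $w_i$ be its potential in $\mathbb R^3$. The difference $\wb-w_i$ vanishes on the droplet and is bounded on a fixed sphere around $x_i$. So it is bounded in between. By Schauder estimates at scale $R$, its contribution to $V$ is $O(R^{-1})$ in the scale-invariant $C^{6,\alpha}$-norm.

\emph{Step 2: one shrinking step.} Suppose the droplet has center $x$, radius $R'$ and $\|k\|_8=\vartheta$ at time $t'$. Keep $x$ fixed, and set $R(t)^3=R'^3-3\sigma(t-t')$ and $\tau=\log(R'/R)$. By Step~1,
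\[
\partial_\tau k=\mathcal P_1(k)+f,\qquad\mathcal P_1(0)=0,\qquad\|f\|_5\le C_*R',
\]
where $\mathcal P_1$ is the flow of an isolated droplet in these variables. It differs from $\mathcal P/\sigma$ by the term $1+k$, so \eqref{MR} applies to $\mathcal L_1=\mathcal P_1'(0)$.

We compute $\mathcal L_1$ at $R=1$, for a spherical harmonic $k$ of degree $l$. To first order, $H=2+(l-1)(l+2)k$. The inner and outer potentials are
\[
\sigma\big(2+(l-1)(l+2)k|x|^l\big),\qquad\sigma\big(2|x|^{-1}+l(l+1)k|x|^{-l-1}\big).
\]
Since $V=\sigma(\partial_\tau k-1-k)$ to first order,
\[
\mathcal L_1k=\big(3-\tfrac12l(2l^2+3l-1)\big)k .
\]
The eigenvalues with $l\ge2$ are at most $-10$. If $\Pi$ is the projection onto these modes, then $\|e^{\tau\mathcal L_1}\Pi k\|_8\le C_1e^{-9\tau}\|k\|_8$.

For fixed $\tau_0$, and small $\vartheta$ and $r_0$, \eqref{MR} and a continuity argument give
\[
\sup_{[0,\tau_0]}\|k\|_8\le C(\vartheta+R'),\qquad\|k(\tau_0)-e^{\tau_0\mathcal L_1}k(0)\|_8\le C(\vartheta^2+R').
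\]
The radial graph of $1+c_0+c\cdot\theta$ agrees to second order with the sphere of center $c$ and radius $1+c_0$. We can therefore absorb the modes $l\le1$ of $k(\tau_0)$ into a new center and a new radius $R''$. The new graph function has norm
\[
\vartheta''\le C_2\big(\|\Pi k(\tau_0)\|_8+\|k(\tau_0)\|_8^2\big),
\]
with $C_2$ independent of $\tau_0$. Choose $\tau_0\ge\log4$ with $C_1C_2e^{-9\tau_0}\le\frac14$. For small $\vartheta$ and $r_0$ we obtain
\[
\vartheta''\le\tfrac12\vartheta+CR',\qquad\tfrac12e^{-\tau_0}R'\le R''\le\tfrac12R' .
\]
The center moves by at most $R'$, and the step lasts a time comparable to $R'^3$.

After $m$ steps, $R\le2^{-m}r_i$ and $\vartheta\le C2^{-m}(\vartheta_0+mr_0)$. The center stays within $3r_0$ of $x_i$. This improves the hypothesis if $\vartheta_0$ and $r_0$ are small. It also shows that the droplet becomes round, and that its remaining lifetime is comparable to $R^3$. We take $r_0$ so small that all lifetimes are less than $T$.

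\emph{Step 3: continuation.} By (S1) and the estimates above, the classical solution can stop only at a time $T_*$ at which some radii tend to zero. These radii are comparable to $(T_*-t)^{1/3}$, and the corresponding droplets have area $O((T_*-t)^{2/3})$. The other components have bounded curvature and velocity near $T_*$, so their area is Lipschitz in time. They stay bounded in $C^{8,\alpha}$, so they converge in $h^{8+\alpha'}$ for every $\alpha'<\alpha$. Thus $T_*$ is a Type~I extinction time, and (S1) restarts the flow from the limit.

To justify the continuity arguments across these times, fix exponents $\alpha_0>\dots>\alpha_n$ in $(0,1)$, and choose the constants above to work for all of them. After the $l$-th restart, every component is continuous in $h^{8+\alpha_l}$ over its whole past. Steps~1 and~2 then apply from time $0$ with exponent $\alpha_l$, since they use only bounds on the forcing terms. After at most $n$ restarts only $\Sigma(t)$ remains, and it exists up to time $T$.
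\end{proof}

The conditions of Theorem~\ref{round} hold on an open set of initial interfaces, and they place no restriction on the ratios of the radii. The theorem can also be applied at a later time. If one component of a classical solution shrinks to a point, the remaining interface converges smoothly to an interface that avoids this point, and the small component is $\vartheta_0$-close to a sphere after rescaling along a sequence of times tending to the singular time, then the singularity is of Type~I.

\end{document}
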